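# Convexity of Chebyshev sets in infinite-dimensional Banach spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinite-dimensional Banach spaces in which every Chebyshev set is convex. Every separable reflexive space acquires this property after an arbitrarily small change of norm. In the other direction, we prove that every infinite-dimensional strictly convex reflexive space contains a nonconvex Chebyshev set. Hence the Chebyshev sets of a Banach space are exactly its nonempty closed convex sets if and only if the space is finite-dimensional, smooth and strictly convex. The nonconvex sets come from suprema of affine functions with exactly one active function at every point.

## 1. Introduction

All spaces are real. A subset $C$ of a Banach space $X$ is a *Chebyshev set* if every point of $X$ has exactly one nearest point in $C$. Such a set is nonempty and closed. The problem of deciding in which spaces Chebyshev sets must be convex goes back to Efimov and Stechkin [11] and Klee [16].

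The problem is closely tied to the calculus of supremum functions. Correa, Hantoute and López [9] compute the subdifferential of a supremum over a compact index set, with upper semicontinuous dependence on the index. For affine functions with bounded slopes, their formula gives the weak\* closed convex hull of the active slopes. Without compactness, the known formulas also use almost active functions (see [8]). One may ask whether attainment and uniqueness of the active index can replace compactness. Chebyshev sets are the classical instance of this question: in a Hilbert space,
$$\tfrac12\big(\|x\|^2-\operatorname{dist}(x,C)^2\big)=\sup_{c\in C}\big(\langle x,c\rangle-\tfrac12\|c\|^2\big),$$
and the active indices are the nearest points.

### Previous results

- In a finite-dimensional smooth space, every Chebyshev set is convex. If the space is also strictly convex, the Chebyshev sets are exactly the nonempty closed convex sets. This line of work starts with Bunt and Motzkin; see [12, 16, 18].
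- In infinite dimensions, the convexity theorems of Efimov–Stechkin, Klee, Asplund and Vlasov make an extra assumption on the set. Examples are weak closedness, approximative compactness and continuity of the metric projection [3, 4, 12, 18]. To my knowledge, no infinite-dimensional Banach space was known in which every Chebyshev set is convex.
- Nonconvex examples in nonsmooth spaces are classical. Johnson [14], with a correction by Jiang [13], gave one in an incomplete inner product space.
- Bardamov and Skvortsov [5] recently proved that every infinite-dimensional Hilbert space contains a nonconvex Chebyshev set. Their example in $\ell_2$ is a *Klee cavern*: its complement is bounded and convex.

The example of [5] lifts to strictly convex reflexive spaces that have $\ell_2$ as an isometric quotient. This does not cover, for instance, $\ell_p$ with $p\ne2$.

### New results

**Theorem A.** Let $X$ be a separable infinite-dimensional reflexive Banach space and let $\varepsilon>0$. There is a Fréchet smooth norm on $X$, within a factor $1+\varepsilon$ of the given one, for which every Chebyshev set is convex.

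For $X=\ell_2$, the new unit ball is the sum of the Euclidean ball and countably many short segments.

A norm is *locally uniformly rotund* (LUR) if $\|x_k\|=\|x\|=1$ and $\|x_k+x\|\to2$ imply $x_k\to x$.

**Theorem B.** Let $X$ be an infinite-dimensional Banach space that is either

1. reflexive and strictly convex, or
2. separable and LUR.

Then $X$ contains a nonconvex Chebyshev set. If $X$ is moreover separable and smooth, then for every $\varepsilon>0$ it contains a Chebyshev set whose complement $U$ is convex and satisfies
$$\{\|x\|<1\}\subset U\subset\{\|x\|<1+\varepsilon\}.$$

This covers all infinite-dimensional uniformly convex spaces. It gives Klee caverns in $\ell_p$ and $L_p[0,1]$ for $1<p<\infty$. It also determines exactly where the Bunt–Motzkin characterization holds.

**Corollary.** The Chebyshev sets of a Banach space are exactly its nonempty closed convex sets if and only if the space is finite-dimensional, smooth and strictly convex.

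Theorem B rests on a result about supremum functions.

**Theorem C.** Let $X$ be a separable, infinite-dimensional, smooth Banach space. Let $G$ be the set of norm-attaining functionals of norm one. Assume that $G$ is a weak\* $G_\delta$ subset of $B_{X^*}$, as it is when $X$ is reflexive. For every $\varepsilon>0$ there is a weak\* continuous convex function $h:B_{X^*}\to[0,\varepsilon]$ such that, for every $x\in X$, exactly one maximizer in
$$F(x)=\max_{f\in B_{X^*}}\big(f(x)-h(f)\big)\tag{1}$$
belongs to $G$.

Viewed as a supremum over $G$, the function $F$ has exactly one active function at each point, and its slope has norm one. Yet the $F$ we construct attains its minimum. So attainment and uniqueness cannot replace compactness in any of these spaces.

The short passage from Theorem C to a Klee cavern is the Banach space form of [5, Proposition 2.1]. The construction of $h$ differs from the explicit Hilbert space constructions in [5].

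### Results used

A norm is *Kadec–Klee* if $x_k\to x$ weakly and $\|x_k\|\to\|x\|$ imply $x_k\to x$. LUR norms are strictly convex and Kadec–Klee. A functional $f$ is a *Fréchet subgradient* of $\varphi$ at $x$ if $\varphi(x+w)\ge\varphi(x)+f(w)-o(\|w\|)$.

Besides textbook functional analysis, we use four facts.

**(F1)** On a separable reflexive space, the LUR norms with LUR dual norm are dense among the equivalent norms. A norm with LUR dual is Fréchet differentiable away from $0$ [10, Chapter II].

**(F2)** (Borwein–Preiss [7].) Suppose a Banach space has a Fréchet smooth norm, $\varphi$ is continuous and bounded below, and $\eta>0$. Then there is $x$ with $\varphi(x)<\inf\varphi+\eta$ at which $\varphi$ has a Fréchet subgradient of norm less than $\eta$.

**(F3)** (Lau [17]; see also [6].) In a reflexive space with a Kadec–Klee norm, the points that have a nearest point in a given nonempty closed set contain a dense $G_\delta$ set.

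**(F4)** (Lusin–Souslin [15, Theorem 13.7].) Every Borel subset of a Polish space is a continuous bijective image of a closed subset of $\mathbb N^{\mathbb N}$.

## 2. Proof of Theorem A

The unit ball will have segments as Minkowski summands, in a dense set of directions. Each summand forces Chebyshev sets to be convex in its direction. Directional convexity of Chebyshev sets has also been studied by Alimov and Shchepin [1].

### 2.1. Connectedness

Results of the following kind are due to Vlasov and Tsar'kov; see [2, 18]. We prove the case we need, using the subgradient method of [6].

**Lemma 1.** Let $X$ be reflexive, with a Kadec–Klee norm whose dual norm is LUR. Then the intersection of a Chebyshev set $C$ with any open ball is connected or empty.

*Proof.* By translation, take the ball to be $W=\{\|x\|<R\}$. Suppose $C\cap W$ is the disjoint union of nonempty sets $C_1,C_2$, both closed in $W$. Put $d_i=\operatorname{dist}(\cdot,C_i)$ and $m=\max(d_1,d_2)$.

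Since $m(0)<R$, we can choose $\theta\in(0,1)$ and $\eta\in(0,1-\theta)$ with $m(0)+2\eta<\theta R$. Apply (F2) to $m(x)+\theta\sqrt{\|x\|^2+\eta^2}$. The second term is Fréchet differentiable and $\theta$-Lipschitz. We obtain a point $x$ with $m(x)+\theta\|x\|<\theta R$ at which $m$ has a Fréchet subgradient $f$ with $\|f\|<1$.

Put $r=m(x)$. Then $r+\|x\|<R$. Also $r>0$, because $C_1$ and $C_2$ are disjoint and closed in $W$.

We claim that $d_1(x)=d_2(x)=r$. Otherwise $m=d_i$ near $x$ for one $i$. For small $t>0$, choose $c\in C_i$ with $\|x-c\|<r+t^2$. Moving a distance $t$ towards $c$ decreases $m$ by at least $t-t^2$, which contradicts $\|f\|<1$.

Points outside $W$ are at distance at least $R-\|x\|>r$ from $x$. So the nearest point $a$ to $x$ in $C$ lies in $W$, say in $C_1$, and $\|x-a\|=r$. We shall find a second nearest point in $C_2$.

Choose $b_k\in C_2$ with $\|x-b_k\|\le r+k^{-2}$. There are numbers $\gamma_k\to0$ such that, whenever $\|w\|\le1/k$,
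$$\max\big(\|x+w-a\|,\|x+w-b_k\|\big)-f(w)\ \ge\ m(x+w)-f(w)\ \ge\ r-\gamma_k/k .$$
The maximum on the left equals the maximum of $p(x+w-a)+q(x+w-b_k)$ over $p,q\in X^*$ with $\|p\|+\|q\|\le1$. By the minimax theorem there are $p_k,q_k$ with $\|p_k\|+\|q_k\|\le1$ and
$$p_k(x-a)+q_k(x-b_k)-\tfrac1k\|p_k+q_k-f\|\ \ge\ r-\gamma_k/k .$$
We also have $p_k(x-a)\le r\|p_k\|$ and $q_k(x-b_k)\le r\|q_k\|+k^{-2}$. It follows that
$$\|p_k+q_k-f\|\to0,\qquad \|p_k\|+\|q_k\|\to1,$$
$$p_k(x-a)-r\|p_k\|\to0,\qquad q_k(x-b_k)-r\|q_k\|\to0 .$$

Pass to a subsequence along which $\|p_k\|\to\lambda$ and $b_k\to b$ weakly. Let $j$ be the unit functional with $j(x-a)=r$. Since the dual norm is LUR, $p_k\to\lambda j$ in norm. Hence $q_k\to q:=f-\lambda j$ in norm, and $\|q\|=1-\lambda$. If $q=0$, then $\lambda=1$ and $\|f\|=1$. So $q\ne0$.

Now $q(x-b)=r\|q\|$, which gives $\|x-b\|=r=\lim\|x-b_k\|$. By the Kadec–Klee property, $b_k\to b$. Since $b\in W$, we get $b\in C_2$. Thus $a$ and $b$ are distinct nearest points to $x$, a contradiction. ∎

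### 2.2. The norm

By (F1) we may start from a norm $|\cdot|$ that is LUR and has LUR dual. Let $B_0$ be its closed unit ball.

**Lemma 2.** Let $K$ be nonempty, compact, convex and symmetric. Then $B_0+K$ is the unit ball of an equivalent Kadec–Klee norm with LUR dual. If a segment $[y,y']$ lies in its unit sphere, then $y-y'\in2K$.

*Proof.* The set $B_0+K$ is closed, bounded, convex and symmetric, and it contains $B_0$. The dual norm is $\|f\|=|f|+\max_K f$.

Suppose $\|f_k\|=\|f\|=1$ and $\|f_k+f\|\to2$. Both terms of the dual norm are subadditive, so $|f_k|+|f|-|f_k+f|\to0$. Write $\hat f=f/|f|$. The triangle inequality gives
$$\min(|f_k|,|f|)\,\big(2-|\hat f_k+\hat f|\big)\le|f_k|+|f|-|f_k+f| .$$
Hence $\hat f_k\to\hat f$, and so $f_k=\hat f_k/\|\hat f_k\|\to f$. The dual norm is therefore LUR.

Next let unit vectors $y_k=b_k+z_k$, with $b_k\in B_0$ and $z_k\in K$, converge weakly to a unit vector $y$. Every subsequence has a further subsequence along which $z_k\to z\in K$ and $b_k\to b=y-z\in B_0$ weakly. We have $|b|=1$, since otherwise $y$ would be interior to $B_0+K$. So $b_k\to b$ in norm. This proves the Kadec–Klee property.

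Finally let $[y,y']$ lie in the unit sphere, and write $y=b+z$, $y'=b'+z'$ as above. A nonzero functional supporting $B_0+K$ at the midpoint attains its maximum over $B_0$ at both $b$ and $b'$. Strict convexity gives $b=b'$, so $y-y'=z-z'\in2K$. ∎

Choose a linearly independent sequence that is dense in the unit sphere. Multiply its terms by sufficiently fast decreasing positive numbers to get vectors $v_n$ such that $\sum|v_n|$ is as small as we wish and
$$2\sum_{k>n}|v_k|<\operatorname{dist}_{|\cdot|}\big(v_n,\operatorname{span}\{v_1,\dots,v_{n-1}\}\big)\qquad(n\ge1).$$
Put
$$Z=\Big\{\sum_k t_kv_k:\ |t_k|\le1\Big\},\qquad Z_n=\Big\{\sum_{k\ne n}t_kv_k:\ |t_k|\le1\Big\}.$$
These sets are compact, convex and symmetric, and
$$v_n\notin2Z_n.\tag{2}$$

Let $\|\cdot\|$ be the norm with unit ball $B_0+Z$. It is as close to $|\cdot|$ as we wish, and it is Fréchet smooth by Lemma 2 and (F1).

### 2.3. Convexity

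Let $C$ be a Chebyshev set for $\|\cdot\|$, and let $d$ be its distance function. Fix $n$ and write $v=v_n$. Let $\|\cdot\|'$ be the norm with unit ball $B'=B_0+Z_n$, and let $g$ be the distance to $C$ in that norm. Since $B_0+Z=B'+[-v,v]$, for $R>0$ we have
$$\|y\|\le R\iff\|y+\tau v\|'\le R\ \text{ for some }|\tau|\le R.\tag{3}$$
The same equivalence holds with all three inequalities strict. Therefore
$$\{d<R\}=\{g<R\}+(-R,R)\,v.\tag{4}$$

**Step 1.** *Suppose $s<t<s'<s+2R$, $g(x+sv)<R$ and $g(x+s'v)<R$. Then $g(x+tv)<R$.*

Moving $x$ along the line, we may assume $-R<s<s'<R$. Consider the open $\|\cdot\|'$-balls of radius $R$ centred at the points $x+\tau v$. Let $W_1$ be their union over $-R<\tau\le t$, and $W_2$ their union over $t\le\tau<R$.

Both sets are open and meet $C$. Their union is the open $\|\cdot\|$-ball of radius $R$ about $x$. By Lemmas 1 and 2, some $c\in C$ lies in $W_1\cap W_2$. The convex function $\tau\mapsto\|x+\tau v-c\|'$ is then less than $R$ at some $\tau\le t$ and at some $\tau\ge t$. Hence it is less than $R$ at $t$.

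**Step 2.** *For every $R>0$, the set $\{g<R\}$ meets every line parallel to $v$ in a convex set.*

Suppose not. Then there are $y_0\in X$ and $\ell>0$ such that the continuous function
$$R(y)=\max_{0\le t\le\ell}g(y+tv)$$
satisfies $R(y_0)>\max\big(g(y_0),g(y_0+\ell v)\big)$. Put $\delta=\frac32R(y_0)$. Choose an open neighbourhood $V$ of $y_0$ on which
$$R(y)>\max\big(g(y),g(y+\ell v)\big),\qquad R(y)<\delta<2R(y).$$

For $y\in V$, the set
$$P(y)=\{t\in[0,\ell]:\ g(y+tv)=R(y)\}$$
is a nonempty compact subset of $(0,\ell)$. Let $[\alpha,\beta]$ be one of its connected components, allowing $\alpha=\beta$. There are parameters $t$ with $g(y+tv)<R(y)$ arbitrarily close to $\alpha$ on the left, and arbitrarily close to $\beta$ on the right. By Step 1, $\beta-\alpha\ge2R(y)$. Thus every component of $P(y)$ has length at least $2R(y)>\delta$.

It follows that $V$ is covered by the countably many relatively closed sets
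$$V_s=\{y\in V:\ [s,s+\delta]\subset P(y)\},\qquad s\in\mathbb Q .$$
By Baire's theorem, some $V_s$ has nonempty interior. Apply (F3) to $\|\cdot\|'$, which is Kadec–Klee by Lemma 2. We find $y\in V_s$ such that $y+sv$ and $y+(s+\delta)v$ both have $\|\cdot\|'$-nearest points in $C$. Call them $c$ and $c'$.

Write $R=R(y)$. By the bound on the lengths of components, there is $t$ with
$$[s,s+\delta]\subset[t-R,t+R]\subset P(y).$$
Put $x=y+tv$. By (4), $d(x)\ge R$. By (3), $\|x-c\|\le R$ and $\|x-c'\|\le R$. Since $C$ is Chebyshev, $c=c'$.

On $[s,s+\delta]$, the convex function $\tau\mapsto\|y+\tau v-c\|'$ is at least $g(y+\tau v)=R$, and it equals $R$ at both endpoints. So it is constant there. By Lemma 2, $(\delta/R)v\in2Z_n$. Since $\delta/R>1$, this gives $v\in2Z_n$, contrary to (2).

**Step 3.** By Step 2 and (4), each set $\{d<R\}$ meets every line parallel to any $v_n$ in a convex set.

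Let $a,b\in C$, $\theta\in[0,1]$ and $R>0$. The directions of the $v_n$ are dense, so there are $n$ and $\tau$ with $\|a+\tau v_n-b\|<R$. Both $a$ and $a+\tau v_n$ lie in $\{d<R\}$, hence so does $a+\theta\tau v_n$. Therefore $d(a+\theta(b-a))<2R$. Letting $R\to0$ gives $a+\theta(b-a)\in C$. This proves Theorem A. ∎

## 3. Proof of Theorem C

Let $Q=B_{X^*}$ with the weak\* topology. Choose a dense sequence $(w_i)$ in the unit sphere $S_X$, and metrize the compact space $Q$ by $\sum_i2^{-i}|(f-g)(w_i)|$. Put
$$E_n=\operatorname{span}\{w_1,\dots,w_n\},\qquad[f]_n=\{g\in Q:\ g=f\text{ on }E_n\}.$$
The set $[f]_n$ is closed and has diameter at most $2^{1-n}$.

We use two elementary observations.

**(G1)** If $f\in G$ and $f(e)=1$ with $e\in S_X$, then by smoothness $f$ is the only element of $Q$ taking the value $1$ at $e$. In particular, $f$ is an extreme point of $Q$.

**(G2)** If $f\in Q\setminus G$ and $f(x)=\max_{g\in Q}g(x)$, then $x=0$.

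We shall exhaust $Q\setminus G$ by compact sets. At each stage we choose one point of $G$ in each set of maximizers that meets the current compact set. We then raise $h$ so that the other points of $G$ drop out of those sets. For this to work, the chosen points must form a relatively closed subset of $G$.

### 3.1. Choosing a relatively closed set

**Lemma 3.** Let $f\in Q\setminus G$, let $n\ge1$, and let $O\supset G$ be open in $Q$. There are a compact neighbourhood $N$ of $f$ and a continuous map $\tau:N\to O\setminus G$ with $\tau(f')\in[f']_n$ for all $f'\in N$.

*Proof.* Since $f\notin G$ and $E_n$ is finite-dimensional, $\|f|_{E_n}\|<1$. By Hahn–Banach there is $g_0\in[f]_n$ with $\|g_0\|<1$.

Choose $z\in X\setminus E_n$. The function $e\mapsto\|z+e\|-f(e)$ is coercive on $E_n$, so it has a minimizer $e_0$. The derivative $g_1$ of the norm at $z+e_0\neq0$ then belongs to $G\cap[f]_n$. For small $t>0$, the functional $g=(1-t)g_1+tg_0$ lies in $O\cap[f]_n$ and has norm less than one.

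Let $P$ be a bounded projection of $X$ onto $E_n$, and put $\tau(f')=g+(f'-f)\circ P$. This map is weak\*-to-norm continuous, and $\tau(f')=f'$ on $E_n$. For $f'$ near $f$, the value $\tau(f')$ has norm less than one and lies in $O$. ∎

Every open cover of a subspace of $\mathbb N^{\mathbb N}$ is refined by a partition into clopen sets. We use this to patch local choices together.

**Lemma 4.** Let $L\subset Q\setminus G$ be compact and $\Omega\subset\mathbb N^{\mathbb N}$ closed. Let $\phi:\Omega\to L$ be continuous and $m:\Omega\to\mathbb N$ locally constant. There is a continuous map $c:\Omega\to G$ such that
$$c(\sigma)\in[\phi(\sigma)]_{m(\sigma)}\quad(\sigma\in\Omega),\qquad\overline{c(\Omega)}\cap G=c(\Omega).$$

*Proof.* Write $G=\bigcap_{j\ge1}O_j$ with $O_j$ open. Put $O_0=Q$, $K_0=L$, $\phi_0=\phi$ and $n_0=m$. For $j\ge1$ we construct compact sets $K_j\subset Q\setminus G$, continuous maps $\phi_j:\Omega\to K_j\cap O_j$, and locally constant functions $n_j:\Omega\to\mathbb N$ such that
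$$n_j(\sigma)>\max\big(n_{j-1}(\sigma),\sigma_j\big),\qquad\phi_j(\sigma)\in[\phi_{j-1}(\sigma)]_{n_j(\sigma)}\subset O_{j-1}.\tag{5}$$
Here $\sigma_j$ is the $j$-th coordinate of $\sigma$.

Suppose step $j-1$ is complete. Near any given $\sigma$, every sufficiently large constant value of $n_j$ satisfies the inequality and the last inclusion in (5). A clopen partition therefore gives $n_j$.

For each $n$, cover $K_{j-1}$ by the interiors of finitely many neighbourhoods $N$ from Lemma 3, applied with $n$ and $O_j$. Let $K^{(n)}$ be the union of the corresponding sets $\tau(N\cap K_{j-1})$. It is a compact subset of $O_j\setminus G$, and each of its points is within $2^{1-n}$ of $K_{j-1}$. Hence
$$K_j=K_{j-1}\cup\bigcup_nK^{(n)}$$
is compact and misses $G$.

Partition each set $\{n_j=n\}$ into clopen pieces, each mapped by $\phi_{j-1}$ into one of the neighbourhoods $N$ chosen for $n$. On such a piece put $\phi_j=\tau\circ\phi_{j-1}$. This completes the induction.

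By (5), for all $i\ge j$ the point $\phi_i(\sigma)$ lies in $[\phi_{j-1}(\sigma)]_{n_j(\sigma)}$. This closed set has diameter at most $2^{1-j}$. So $\phi_i$ converges uniformly to a continuous map $c$, and $c(\sigma)$ lies in each of these sets. Consequently $c(\sigma)\in G\cap[\phi(\sigma)]_{m(\sigma)}$, and
$$\operatorname{dist}(c(\sigma),K_{j-1})\le2^{-\sigma_j}\qquad(j\ge1).$$

Suppose $c(\sigma^k)\to g\in G$. Since $g$ has positive distance from each $K_{j-1}$, the sequence $(\sigma^k_j)_k$ is bounded for every $j$. So a subsequence of $(\sigma^k)$ converges to some $\sigma\in\Omega$, and $g=c(\sigma)$. ∎

### 3.2. Pairs and stages

A *pair* $(h,p)$ consists of a continuous function $h:Q\to\mathbb R$ and a weak\*-to-norm continuous map $p:Q\to X$ such that
$$h(g)\ge h(f)+(g-f)(p(f))\qquad(f,g\in Q).\tag{6}$$
Then $h$ is convex. Let $M_h(x)$ be the set of maximizers of $f\mapsto f(x)-h(f)$ on $Q$. This set is nonempty and convex, and (6) says that $f\in M_h(p(f))$.

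**Lemma 5.** If $(h,p)$ is a pair and $M_h(x)\not\subset G$, then $M_h(x)=p^{-1}(x)$.

*Proof.* The inclusion $\supset$ is (6). Let $g\in M_h(x)$ and $g'\in Q$, and put $g_t=g+t(g'-g)$ for $0<t\le1$. Maximality and (6) give
$$t(g'-g)(x)\le h(g_t)-h(g)\le t(g'-g)(p(g_t)).$$
Divide by $t$ and let $t\to0$. This shows that $g$ maximizes evaluation at $x-p(g)$ over $Q$.

Now take $f\in M_h(x)\setminus G$. Then
$$(f-g)(x)=h(f)-h(g)\ge(f-g)(p(g)).$$
So $f$ also maximizes evaluation at $x-p(g)$. By (G2), $p(g)=x$. ∎

A *stage* $(h,p,R)$ is a pair together with a compact set $R\subset Q$ satisfying two conditions.

**(a)** For every $x\in p(R)$, the set $M_h(x)$ is contained in $R$ and contains exactly one point of $G$.

**(b)** For every point of $Q\setminus R$ there are a neighbourhood $V$ and an integer $m$ such that $h$ and $p$ are constant on $[f]_m$ for each $f\in V$.

For example, $(0,0,\emptyset)$ is a stage.

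**Lemma 6.** Let $(h,p,R)$ be a stage, let $L\subset Q\setminus G$ be nonempty and compact, and let $0<\eta\le1$. There is a stage $(h',p',R')$ such that
$$R'\supset R\cup L,\qquad h\le h'\le h+\eta,\qquad\sup_Q\|p'-p\|\le\eta,$$
and such that $h'=h$ and $p'=p$ on $R'$.

*Proof.* Put $Y=p(R)\cup p(L)$, a compact subset of $X$.

**Step 1: the points to keep.** In each nonempty fibre of $p|_L$, choose the point $f$ for which $(f(w_i))_i$ is lexicographically least. It exists by compactness. The points not chosen form the union, over $i,k\ge1$, of the compact sets
$$\{f\in L:\ \exists g\in L,\ p(g)=p(f),\ g(w_l)=f(w_l)\text{ for }l<i,\ g(w_i)\le f(w_i)-1/k\}.$$
So the chosen points form a Borel set. Removing $p^{-1}(p(R))$ leaves a Borel set $A\subset L\setminus R$ that $p$ maps bijectively onto $Y\setminus p(R)$.

By (F4) there is a continuous bijection $\phi:\Omega\to A$ with $\Omega\subset\mathbb N^{\mathbb N}$ closed. By (b) and a clopen partition, there is a locally constant $m$ such that $p$ is constant on each $[\phi(\sigma)]_{m(\sigma)}$.

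Take $c$ from Lemma 4 and put $T=c(\Omega)\subset G$. Since $p\circ c=p\circ\phi$, the map $p$ sends $T$ bijectively onto $Y\setminus p(R)$. The compact set $D=R\cup L\cup\overline T$ satisfies
$$p(D)=Y,\qquad D\cap G=(R\cap G)\cup T .$$
We claim that
$$M_h(x)\cap D\cap G\ \text{ is a single point for every }x\in Y.\tag{7}$$
For $x\in p(R)$, this follows from (a). For $x\in Y\setminus p(R)$, the set $M_h(x)$ meets $L$, so it equals $p^{-1}(x)$ by Lemma 5. It therefore misses $R$ and meets $T$ exactly once.

**Step 2: the set $R'$.** For $x\in X$ put $\beta(x)=\max_{g\in D}\big(g(x)-h(g)\big)$, and define
$$R'=\{f\in Q:\ f(x)-h(f)\le\beta(x)\text{ for all }x\in X\}.$$
This is a compact set containing $D$. We claim that
$$R'\cap G=D\cap G,\qquad p(R')=Y.\tag{8}$$

Let $f\in R'\cap G$, with $f(e)=1$ and $e\in S_X$. Take $x=te$ in the defining inequality, divide by $t$, and let $t\to\infty$. This gives $\max_{g\in D}g(e)\ge1$. By (G1), $f\in D$, and so $p(f)\in Y$.

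Let $f\in R'\setminus G$, and take $x=p(f)$. Since $f\in M_h(x)$, the defining inequality shows that some $g\in D$ belongs to $M_h(x)$. By Lemma 5, $p(f)=p(g)\in Y$. This proves (8).

**Step 3: raising $h$ outside $R'$.** We use a smoothed maximum that locally involves only finitely many terms, in the spirit of Kuiper's smooth norm on $c_0$ (see [10]).

Let $(x_i)$ be a sequence in $\bigcup_nE_n$ that is dense in $X$. Put
$$u_i(f)=\varepsilon_i\big(f(x_i)-h(f)-\beta(x_i)\big),$$
where the $\varepsilon_i>0$ are so small that
$$\sum_i\varepsilon_i\le1,\qquad\sum_i\sup_Q|u_i|\le\eta,\qquad\sum_i\varepsilon_i\sup_{f\in Q}\|x_i-p(f)\|\le\eta .$$
Since $\beta$ is continuous, $R'=\{f:\ u_i(f)\le0\text{ for all }i\}$.

For $f\in Q$, let $s(f)\in[0,\eta]$ be the solution of
$$s=\sum_i\big(u_i(f)-s\big)^+ .\tag{9}$$
It exists and is unique, because on $s\ge0$ the right side is continuous, nonincreasing and at most $\eta$. Put $\lambda_i(f)=(u_i(f)-s(f))^+$, so that $\sum_i\lambda_i=s$. Note that $s(f)=0$ exactly when $f\in R'$.

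We have $|s(f)-s(g)|\le\sup_i|u_i(f)-u_i(g)|$. Indeed, if $s(f)-s(g)$ exceeded this supremum, then $\lambda_i(f)\le\lambda_i(g)$ for all $i$, which would give $s(f)\le s(g)$. Since $\sup_Q|u_i|\to0$, it follows that $s$ and all the $\lambda_i$ are continuous.

Define
$$\Theta=\tfrac12\Big(s^2+\sum_i\lambda_i^2\Big),\qquad h'=h+\Theta,\qquad p'(f)=p(f)+\sum_i\varepsilon_i\lambda_i(f)\big(x_i-p(f)\big).$$
The series converge uniformly, so $h'$ and $p'$ are continuous. We have $0\le\Theta\le s^2\le\eta$ and $\|p'-p\|\le\eta$. Moreover, $h'=h$ exactly on $R'$, and $p'=p$ there.

To check (6) for $(h',p')$, fix $f,g\in Q$. Since $u_i\le\lambda_i+s$, with equality wherever $\lambda_i>0$,
$$\sum_i\lambda_i(f)u_i(f)=2\Theta(f),$$
$$\sum_i\lambda_i(f)u_i(g)\le\sum_i\lambda_i(f)\lambda_i(g)+s(f)s(g)\le\Theta(f)+\Theta(g).$$
Subtracting gives $\Theta(g)-\Theta(f)\ge\sum_i\lambda_i(f)\big(u_i(g)-u_i(f)\big)$. With $\kappa=\sum_i\varepsilon_i\lambda_i(f)\le1$, we obtain
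$$h'(g)-h'(f)\ \ge\ (1-\kappa)\big(h(g)-h(f)\big)+\sum_i\varepsilon_i\lambda_i(f)(g-f)(x_i)\ \ge\ (g-f)(p'(f)).$$
So $(h',p')$ is a pair.

**Step 4: condition (a).** Let $f\in R'$ and $x=p'(f)=p(f)$. Then $x\in Y$ and $f\in M_h(x)$. Since $h'\ge h$ with equality exactly on $R'$,
$$M_{h'}(x)=M_h(x)\cap R'.$$
By (7) and (8), this set contains exactly one point of $G$.

**Step 5: condition (b).** Let $f_0\notin R'$ and put $\delta=s(f_0)/2>0$. Choose $I$ such that $\sup_Q|u_i|<\delta$ for $i>I$. Since $f_0\notin R$, condition (b) for $(h,p,R)$ supplies $V$ and $m$. Shrink $V$ so that $s>\delta$ on $V$, and enlarge $m$ so that $x_1,\dots,x_I\in E_m$.

Let $f\in V$ and $g\in[f]_m$. For $i\le I$ we have $u_i(g)=u_i(f)$. For $i>I$, both $u_i(f)$ and $u_i(g)$ are less than $s(f)$. So $s(f)$ also solves (9) for $g$. Hence $s(g)=s(f)$ and $\lambda_i(g)=\lambda_i(f)$ for all $i$. It follows that $h'(g)=h'(f)$ and $p'(g)=p'(f)$. ∎

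### 3.3. The limit

We may assume $\varepsilon\le1$. Write $Q\setminus G=\bigcup_{k\ge1}L_k$ with $L_k$ nonempty and compact. Starting from $(0,0,\emptyset)$, apply Lemma 6 successively with $L=L_k$ and $\eta=2^{-k}\varepsilon$. This gives stages $(h_k,p_k,R_k)$ with $L_k\subset R_k\subset R_{k+1}$.

The pairs converge uniformly to a pair $(h,p)$ with $0\le h\le\varepsilon$. For each $k$ we have $h\ge h_k$ on $Q$, while $h=h_k$ and $p=p_k$ on $R_k$.

Let $x\in X$. If $M_h(x)\subset G$, then by (G1) it is a nonempty convex set of extreme points of $Q$. So it is a single point.

Otherwise there is $f\in M_h(x)\cap L_k$ for some $k$. By Lemma 5, $x=p(f)=p_k(f)\in p_k(R_k)$. By (a), $M_{h_k}(x)$ lies in $R_k$, where $h=h_k$. Since $h\ge h_k$ everywhere, $M_h(x)=M_{h_k}(x)$. By (a) again, this set contains exactly one point of $G$. This proves Theorem C. ∎

Since $0\in M_h(p(0))$, we also have $F(p(0))=-h(0)\le F(x)$ for all $x$. So $F$ attains its minimum, as stated in the introduction.

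## 4. Proofs of Theorem B and the Corollary

Under either hypothesis of Theorem B, $X$ is strictly convex.

**Case 1: $X$ is not smooth.** This case is classical and does not need infinite dimension. Choose $e\in S_X$ and distinct unit functionals $f_1,f_2$ with $f_1(e)=f_2(e)=1$. Put $C=\{\max(f_1,f_2)\ge1\}$.

For $x\notin C$, let $r=1-\max(f_1(x),f_2(x))>0$. Then $x+re\in C$. If $x+re'\in C$ with $\|e'\|\le1$, then $f_i(e')=1$ for some $i$, and strict convexity gives $e'=e$. So $C$ is Chebyshev.

The functionals $f_1,f_2$ are linearly independent, so some $z$ has $f_1(z)=1=-f_2(z)$. Then $\pm z\in C$ but $0\notin C$.

**Case 2: $X$ is separable and smooth.** We first check that $G$ is a $G_\delta$ set in $Q=B_{X^*}$. If $X$ is reflexive, then $Q\setminus G=\bigcup_k(1-1/k)Q$.

If $X$ is LUR, choose for each $x\in S_X$ and $n\ge1$ a number $\delta(x,n)\in(0,1/n)$ such that
$$y\in S_X,\quad\|x+y\|>2-2\delta(x,n)\quad\Longrightarrow\quad\|x-y\|<1/n .$$
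The set $O_n=\bigcup_{x\in S_X}\{f\in Q:\ f(x)>1-\delta(x,n)\}$ is open and contains $G$. Let $f\in\bigcap_nO_n$. Then $\|f\|=1$. Take $y_k\in S_X$ with $f(y_k)\to1$. For each $n$, this sequence eventually stays within $1/n$ of a single point. So it is Cauchy, and $f$ attains its norm at the limit. Thus $G=\bigcap_nO_n$.

Now take $h$ and $F$ from Theorem C, and put $C=\{F\ge1\}$. The function $F$ is convex and satisfies $\|x\|-\varepsilon\le F(x)\le\|x\|$. So $U=X\setminus C$ is convex and satisfies the inclusions in Theorem B. In particular, $C$ is not convex.

Let $x\in U$ and $r=1-F(x)>0$. Let $f$ be the unique point of $M_h(x)\cap G$. By strict convexity there is exactly one $e\in S_X$ with $f(e)=1$. Then
$$F(x+re)\ge f(x)-h(f)+r=1,$$
so $x+re\in C$.

Conversely, suppose $x+re'\in C$ with $\|e'\|\le1$, and take $g\in M_h(x+re')$. Then
$$1\le g(x)-h(g)+r\,g(e')\le F(x)+r=1 .$$
Equality forces $g\in M_h(x)$ and $g(e')=1$. Hence $g\in G$, so $g=f$ and $e'=e$. Thus $x+re$ is the only point of $C$ within distance $r$ of $x$, and $C$ is Chebyshev.

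**Case 3: $X$ is reflexive and nonseparable.** Choose a closed, separable, infinite-dimensional subspace $Y\subset X^*$, and let $N\subset X$ be its annihilator. Then $(X/N)^*=Y$, so $X/N$ is separable, reflexive and infinite-dimensional.

Each coset of $N$ contains exactly one point of least norm. Distinct unit vectors of $X/N$ therefore lift to distinct unit vectors of $X$, which shows that $X/N$ is strictly convex. By Cases 1 and 2, it contains a nonconvex Chebyshev set $C_0$.

Let $\pi:X\to X/N$ be the quotient map. For $x\in X$ and $c\in C_0$, the distance from $x$ to $\pi^{-1}(c)$ equals $\|\pi x-c\|$ and is attained at exactly one point. Hence $\pi^{-1}(C_0)$ is Chebyshev. It is not convex, because its image $C_0$ is not. This proves Theorem B. ∎

**Proof of the Corollary.** Sufficiency is the classical finite-dimensional theorem recalled in the introduction.

For necessity, suppose the Chebyshev sets of $X$ are exactly the nonempty closed convex sets. A nontrivial segment in $S_X$ would contain many nearest points to $0$, so $X$ is strictly convex. For $f\ne0$, the hyperplane $\{f=1\}$ has a point nearest to $0$, so $f$ attains its norm. By James's theorem, $X$ is reflexive. Theorem B now shows that $X$ is finite-dimensional, and Case 1 shows that it is smooth. ∎
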